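\documentclass[10pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumitem,mdframed}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{mdexample}[theorem]{Example (WASEP)}
\newenvironment{example}{\begin{mdframed}\begin{mdexample}}{\end{mdexample}\end{mdframed}}
\numberwithin{equation}{section}
\newcommand{\iparagraph}[1]{\paragraph{\emph{#1}}}
\def\RR{\mathbb{R}}\def\TT{\mathbb{T}}\def\ZZ{\mathbb{Z}}
\def\I{\mathcal{I}}\def\D{\mathcal{D}}\def\V{\mathcal{V}}\def\L{\mathcal{L}}
\def\X{\mathcal{X}}\def\Z{\mathcal{Z}}\def\H{\mathcal{H}}
\def\vep{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\title{The variational structure of strongly driven lattice gases:\\ $\Gamma$-convergence to the Jensen--Varadhan functional}
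\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Macroscopic fluctuation theory splits the force on a lattice gas into a symmetric part, which generates a gradient flow, and an antisymmetric part, whose variational structure is much less clear. When the antisymmetric force dominates, the dynamics becomes a scalar conservation law. Bellettini, Bertini, Mariani and Novaga proposed that the rate functional then $\Gamma$-converges to a weighted positive entropy production, which generalises the Jensen--Varadhan functional. They proved the lower bound, and the upper bound for a special class of weak solutions. We prove the full $\Gamma$-convergence on the circle. The flux need not be convex, the diffusion may be nonlinear, the mobility may degenerate, and the weak solution need not have bounded variation. As consequences we obtain an energy--dissipation principle for the antisymmetric dynamics, a large-deviation principle for the exclusion process in a slowly diverging field, and the $\Gamma$-limit for lattice gases in any dimension that are driven along a coordinate axis.
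\end{abstract}

\section{Introduction}

For a particle system in detailed balance, the large-deviation rate functional endows the macroscopic equation with a gradient-flow structure~\cite{MPR14}. Without detailed balance, Macroscopic Fluctuation Theory (MFT) separates the driving force into two parts according to their behaviour under time reversal~\cite{BDGJL15}. Patterson, Renger and Sharma~\cite{PRS24} developed this into a general decomposition of the cost $\L(\rho,j)$ of a density $\rho$ and a flux $j$. For a lattice gas with mobility $\chi$ and free energy $\V$ in a constant field $A$, their decomposition reads
\begin{equation}\label{eq:PRS}
 \int_0^T\!\L(\rho,j)\,dt=\frac14\iint\frac{|j+\chi(\rho)A|^2}{\chi(\rho)}+\frac14\iint\frac{|\nabla\rho|^2}{\chi(\rho)}+\frac12\V(\rho(T))-\frac12\V(\rho(0)).
\end{equation}
The first term is the cost $\L_{F^{\rm asym}}$ of the purely antisymmetric dynamics, and the second is a Fisher information. They leave open whether the antisymmetric dynamics has a variational formulation comparable to that of a gradient flow~\cite[Sec.~6]{PRS24}.

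For lattice gases there is a concrete obstruction. The antisymmetric dynamics $\partial_t\rho=\operatorname{div}(\chi(\rho)A)$ is a scalar conservation law. It forms shocks, it has many weak solutions, and the first term in~\eqref{eq:PRS} vanishes on all of them. The missing information has to come from the full cost, which suggests the following question.
\begin{center}
\emph{Which variational structure survives when the antisymmetric force dominates?}
\end{center}
In one dimension, take $A=-1/\vep$ and observe the system for a time $\vep T$. After rescaling time and flux, \eqref{eq:PRS} becomes the case $f=\chi$, $D=1$ of
\begin{equation}\label{eq:Ieps}
 \I_\vep(\rho,j)=\frac1{4\vep}\int_0^T\!\!\int_\TT\frac{\big(j-f(\rho)+\vep D(\rho)\partial_x\rho\big)^2}{\chi(\rho)}\,dx\,dt,\qquad \partial_t\rho+\partial_xj=0 .
\end{equation}
The question thus asks for the $\Gamma$-limit of $\I_\vep$ as $\vep\to0$.

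A candidate comes from the work of Jensen and Varadhan on the totally asymmetric exclusion process~\cite{Jen00,Var04}: only weak solutions of $\partial_t\rho+\partial_xf(\rho)=0$ have finite cost, and each pays for the entropy that it produces with the wrong sign. Bellettini, Bertini, Mariani and Novaga~\cite{BBMN10} formulated this candidate for general fluxes and proved the $\Gamma$-liminf inequality. The matching $\Gamma$-limsup inequality was left open, and to our knowledge it has remained so. The difficulty is that a weak solution of finite cost need not have bounded variation, so that its small shocks cannot be treated one by one. In this paper we prove this inequality.

\subsection{Summary of results}

\iparagraph{Main result.} The entropy production of a weak solution $\rho$ at level $v\in(0,1)$ is the distribution
\begin{equation}\label{eq:mv}
 m_v:=\partial_t(\rho-v)^++\partial_x\big[(f(\rho)-f(v))\mathbf 1_{\{\rho>v\}}\big].
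\end{equation}
Entropy solutions are those with $m_v\le0$ for all $v$. Writing $m=m_v\,dv$, Theorem~\ref{th:main} states that $\I_\vep$ $\Gamma$-converges to
\begin{equation}\label{eq:I0}
 \I_0(\rho)=\int\frac{D(v)}{\chi(v)}\,m^+(dt,dx,dv).
\end{equation}
Every weak solution of finite cost has a recovery sequence with the same initial datum. We make no convexity assumption on $f$.

\iparagraph{Idea of the proof.} We do not approximate $\rho$ by simpler weak solutions. Instead we let the viscous equation run freely, which costs nothing, and we force it only in layers of width $O(\vep)$ around finitely many straight segments. Two observations make this work.

First, the primitive of the forced solution solves a Hamilton--Jacobi equation, which is a contraction in the supremum norm. An error in the flux that is small in $L^1_tL^\infty_x$ can therefore be left uncorrected, although correcting it would cost an amount of order $1/\vep$. Away from finitely many large shocks, a mollification of $\rho$ has an error of exactly this kind.

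Second, the forcing depends on the local density. This lets us bound its cost sharply without knowing anything about the solution that it produces.

\iparagraph{Applications.} The decomposition~\eqref{eq:PRS} passes to the limit (Theorem~\ref{th:EDP}):
\begin{equation}\label{eq:introEDP}
 \I_0(\rho)=\D_0(\rho)+\tfrac12\V(\rho(T))-\tfrac12\V(\rho(0)),\qquad \D_0(\rho)=\frac12\int\frac{D}{\chi}\,d|m| .
\end{equation}
The antisymmetric cost and the Fisher information merge into the dissipation $\D_0$, which is carried by the shocks. This is an energy--dissipation principle for the antisymmetric dynamics, and it answers the question of~\cite{PRS24} for these models. We also obtain a large-deviation principle for the weakly asymmetric simple exclusion process (WASEP) in a slowly diverging field (Corollary~\ref{cor:LDP}), and the $\Gamma$-limit on $\TT^d$ for a field along a coordinate axis (Theorem~\ref{th:d}).

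\iparagraph{Scope.} We work on the torus, with a smooth flux that satisfies the usual nondegeneracy condition (A2) below. We do not treat genuinely multi-dimensional fluxes, nor particle systems whose asymmetry is of order one on the lattice scale.

\subsection{Related work}

\subsubsection{The Jensen--Varadhan functional}
The link between~\eqref{eq:Ieps} and the cost of a single non-entropic shock was found by Bodineau and Derrida~\cite{BD06}. The closest work to ours is~\cite{BBMN10}, which is set on the real line. It proves equicoercivity and the $\Gamma$-liminf inequality, and it constructs recovery sequences for \emph{entropy-splittable} solutions. These are, roughly, solutions for which the supports of $m^+$ and $m^-$ are separated. The same gap between upper and lower bounds appears in Mariani's large deviations for stochastic conservation laws on the circle~\cite{Mar10}. Sharp upper bounds for related singular perturbations are known under a $BV$ assumption~\cite{CDL07,Pol08}.

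Quastel and Tsai~\cite{QT25} proved the full large-deviation principle for the totally asymmetric exclusion process. There the flux is quadratic, and the proof uses exact formulas for transition probabilities together with the Hopf--Lax formula. Neither tool is available for~\eqref{eq:Ieps} with a non-convex flux.

\subsubsection{Weak solutions with finite entropy production}
We rely on the structure theorem of De Lellis, Otto and Westdickenberg~\cite{DOW03}, and Lemma~\ref{lem:comm} is a version of their blow-up argument. The Hamilton--Jacobi formulation has been used for such solutions before, for instance by Lamy and Otto~\cite{LO18} for the Burgers equation. Our proof also shows that $m$ is concentrated on the jump set. For the Burgers equation this is a theorem of Marconi~\cite{Mar22}, and more general fluxes have been studied by Ancona, Marconi and Talamini. We do not use these results, and we claim no priority for this by-product.

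\subsubsection{Antisymmetric dynamics in MFT}
Hamiltonian structures for the antisymmetric dynamics of linear jump processes were found in~\cite{PRS24,RS23}. These describe the zero-cost trajectories. Our result concerns the cost of all trajectories, including those with shocks.

\subsection{Summary of notation and outline of the article}
\begin{center}
\begin{tabular}{cll}
$\Omega$ & space-time domain $(0,T)\times\TT$, where $\TT=\RR/\ZZ$ &\\
$\I_\vep$, $\hat\I_\vep$, $\I_0$ & cost, contracted cost and limit cost & Def.~\ref{def:Ieps}, \ref{def:I0}\\
$m$, $\mu$, $J$ & entropy production, marginal of $|m|$, jump set & Def.~\ref{def:I0}, \eqref{eq:J}\\
$h$ & height function of a weak solution & \eqref{eq:h}\\
$s$, $b$, $W$ & speed, entropy production and height function of a jump & \eqref{eq:jump}
\end{tabular}
\end{center}
Section~\ref{sec:theory} contains the main theorem, its proof and the decomposition~\eqref{eq:introEDP}. Section~\ref{sec:LDP} returns to particle systems, Section~\ref{sec:d} treats higher dimensions, and Section~\ref{sec:disc} discusses what remains open.

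\section{Macroscopic theory}\label{sec:theory}

\subsection{Framework and main result}

We assume throughout that
\begin{enumerate}[label=(A\arabic*)]
\item $f,D\in C^\infty([0,1])$ with $D>0$, and $\chi\in C([0,1])$ is positive on $(0,1)$;
\item for every $c\in\RR$ the set $\{v:f'(v)=c\}$ has Lebesgue measure zero.
\end{enumerate}
Put $L:=\max\{1,\|f'\|_\infty\}$. Let $\Z$ be the set of measurable functions $\TT\to[0,1]$ with the weak-$*$ topology, which is compact and metrisable. Let $\X:=C([0,T];\Z)$ with the topology of uniform convergence. A \emph{weak solution} is a distributional solution of $\partial_t\rho+\partial_xf(\rho)=0$ with values in $[0,1]$.

\begin{definition}\label{def:Ieps}
For $\rho\in\X$ and $j\in L^2(\Omega)$ with $\partial_t\rho+\partial_xj=0$ and $\partial_x\rho\in L^2(\Omega)$, the cost $\I_\vep(\rho,j)$ is given by~\eqref{eq:Ieps}, where $0/0=0$ and $a/0=\infty$ for $a>0$. For all other pairs it is $+\infty$. The contracted cost is $\hat\I_\vep(\rho):=\inf_j\I_\vep(\rho,j)$.
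\end{definition}

\begin{definition}\label{def:I0}
For $\rho\in\X$, the \emph{entropy production} $m=m^\rho$ is the distribution on $\Omega\times(0,1)$ given by $\langle m,\varphi\rangle=\int_0^1\langle m_v,\varphi(\cdot,v)\rangle\,dv$, with $m_v$ from~\eqref{eq:mv}. Call $\varphi\in C_c^\infty(\Omega\times(0,1))$ \emph{admissible} if $0\le\varphi(t,x,v)\le D(v)/\chi(v)$. We set
\[
 \I_0(\rho):=\sup\{\langle m,\varphi\rangle:\varphi\text{ admissible}\}
\]
if $\rho$ is a weak solution, and $\I_0(\rho):=+\infty$ otherwise.
\end{definition}

If $\I_0(\rho)<\infty$, then $m$ is a Radon measure and~\eqref{eq:I0} holds. Since $D/\chi$ is bounded away from zero, $m^+$ is finite. Testing with products $\alpha(t)\beta(v)$ gives $|\langle m,\alpha\beta\rangle|\le\|\alpha'\|_{L^1}\|\beta\|_\infty$, so $m^-$ is finite too. For $\eta\in C^2([0,1])$ and $q'=\eta'f'$ we then have
\begin{equation}\label{eq:kin}
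 \partial_t\eta(\rho)+\partial_xq(\rho)=\int_0^1\eta''(v)\,m(\cdot,dv),\qquad\text{and}\qquad \big(\partial_t+f'(v)\partial_x\big)\mathbf 1_{\{\rho>v\}}=-\partial_vm .
\end{equation}

\begin{theorem}\label{th:main}
Assume \textup{(A1)} and \textup{(A2)}.
\begin{enumerate}[label=(\roman*)]
\item If $\vep_n\to0$ and $\sup_n\I_{\vep_n}(\rho_n,j_n)<\infty$, then along a subsequence $\rho_n$ converges in $\X$ and in $L^1(\Omega)$ to a weak solution $\rho$, and $j_n\to f(\rho)$ in $L^2(\Omega)$.
\item If $\vep_n\to0$ and $\rho_n\to\rho$ in $\X$, then $\liminf_n\I_{\vep_n}(\rho_n,j_n)\ge\I_0(\rho)$.
\item If $\I_0(\rho)<\infty$, there are $(\rho_\vep,j_\vep)$ with $\rho_\vep(0)=\rho(0)$ such that, as $\vep\to0$,
\[
 \rho_\vep\to\rho\ \text{ in $\X$ and in }L^1(\Omega),\qquad j_\vep\to f(\rho)\ \text{ in }L^2(\Omega),\qquad \I_\vep(\rho_\vep,j_\vep)\to\I_0(\rho).
\]
\end{enumerate}
In particular, $\hat\I_\vep$ $\Gamma$-converges to $\I_0$ in $\X$, with or without a prescribed initial datum.
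\end{theorem}

Part (iii) is the new statement. Parts (i) and (ii) are the periodic versions of results of~\cite{BBMN10}, and we include their short proofs.

\begin{example}
Here $f(v)=\chi(v)=v(1-v)$ and $D=1$. Both assumptions hold, and $\hat\I_\vep$ is the hydrodynamic rate functional for the field $1/\vep$.
\end{example}

\subsection{Compactness and lower bound}

We use compensated compactness in the following form. It applies because, by (A2), $f$ is not affine on any interval.

\begin{lemma}[Tartar and Murat~\cite{Tar79,Mur81}]\label{lem:TM}
Let $\rho_n$ be functions from an open subset of $\RR^2$ to $[0,1]$. Suppose that for each $\eta\in C^2([0,1])$ and $q'=\eta'f'$, the sequence $\partial_t\eta(\rho_n)+\partial_xq(\rho_n)$ is the sum of a locally bounded sequence of measures and a sequence tending to zero in $H^{-1}_{\rm loc}$. Then $(\rho_n)$ is precompact in $L^1_{\rm loc}$.
\end{lemma}

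\begin{proof}[Proof of Theorem~\ref{th:main}(i) and (ii)]
Let $\I_\vep(\rho,j)<\infty$ and put $g:=j-f(\rho)+\vep D(\rho)\partial_x\rho$, so that $\|g\|_{L^2}^2\le4\vep\|\chi\|_\infty\I_\vep(\rho,j)$. Since $\rho\in L^2_tH^1_x$ and $\partial_t\rho\in L^2_tH^{-1}_x$, the chain rule gives
\begin{equation}\label{eq:chain}
 \partial_t\eta(\rho)+\partial_xq(\rho)=-\partial_x\big[\eta'(\rho)(j-f(\rho))\big]+\eta''(\rho)\,(j-f(\rho))\,\partial_x\rho .
\end{equation}
Moreover,
\begin{equation}\label{eq:young}
 (j-f(\rho))\,\partial_x\rho=\big(g-\vep D(\rho)\partial_x\rho\big)\partial_x\rho\le\frac{g^2}{4\vep D(\rho)} .
\end{equation}
Integrating~\eqref{eq:chain} with $\eta(v)=v^2/2$ and using Young's inequality, we find
\begin{equation}\label{eq:energy}
 \vep\|\partial_x\rho\|_{L^2}^2+\vep^{-1}\|j-f(\rho)\|_{L^2}^2\le C\big(1+\I_\vep(\rho,j)\big).
\end{equation}

\emph{(i)} By~\eqref{eq:energy}, $j_n-f(\rho_n)\to0$ in $L^2$. In particular $j_n$ is bounded in $L^2$, so $(\rho_n)$ is precompact in $\X$ by the Arzel\`a--Ascoli theorem. The first term on the right of~\eqref{eq:chain} tends to zero in $H^{-1}$, and the second is bounded in $L^1$. Lemma~\ref{lem:TM} gives precompactness in $L^1$, and every limit is a weak solution.

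\emph{(ii)} We may assume that the costs are bounded, so that (i) applies. For admissible $\varphi$, the chain rule for the entropy $\eta(t,x,u)=\int_0^u(u-v)\varphi(t,x,v)\,dv$ yields
\begin{equation}\label{eq:test}
 \langle m^{\rho_n},\varphi\rangle=\iint_\Omega\big(j_n-f(\rho_n)\big)\Big(\varphi(t,x,\rho_n)\,\partial_x\rho_n+\int_0^{\rho_n}\!\partial_x\varphi\,dv\Big).
\end{equation}
By~\eqref{eq:young} and~\eqref{eq:energy}, this is at most $\I_{\vep_n}(\rho_n,j_n)+o(1)$. The left-hand side converges to $\langle m^\rho,\varphi\rangle$. Now take the supremum over $\varphi$.
\end{proof}

\subsection{The jump set and its complement}

From now on $\rho$ is a weak solution with $\I_0(\rho)<\infty$. Let $\mu$ be the marginal of $|m|$ on $\Omega$, and define the \emph{jump set}
\begin{equation}\label{eq:J}
 J:=\Big\{z\in\Omega:\limsup_{r\to0}\mu(B_r(z))/r>0\Big\}.
\end{equation}
The \emph{height function} $h$ is the Lipschitz function on $[0,T]\times\RR$, unique up to a constant, with
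\begin{equation}\label{eq:h}
 \partial_xh=\rho,\qquad\partial_th=-f(\rho).
\end{equation}
Fix a smooth nonnegative mollifier supported in the unit ball of $\RR^2$. A subscript $\ell$ denotes space-time mollification at scale $\ell$. Then $\partial_th_\ell+f(\partial_xh_\ell)=f(\rho_\ell)-(f(\rho))_\ell$, and the first lemma says that this error is small where little entropy is produced.

\begin{lemma}\label{lem:comm}
For every $\theta>0$ there are $M\ge1$ and $c>0$ with the following property. If $\rho$ is a weak solution on $B_{M\ell}(z)$ and $\mu(B_{M\ell}(z))\le c\ell$, then $|f(\rho_\ell(z))-(f(\rho))_\ell(z)|\le\theta$.
\end{lemma}
\begin{proof}
By scaling we may take $z=0$ and $\ell=1$. If the claim fails, there are weak solutions $\rho_n$ on $B_n(0)$ with $\mu_n(B_n(0))\le1/n$ that violate the conclusion. By~\eqref{eq:kin} and Lemma~\ref{lem:TM}, a subsequence converges in $L^1_{\rm loc}(\RR^2)$ to a weak solution $u$ with zero entropy production. It suffices to show that $u$ is constant.

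By~\eqref{eq:kin}, for a.e.\ $v$ the function $\mathbf 1_{\{u>v\}}$ depends only on $x-f'(v)t$. If $u$ is not constant, then by (A2) there are two such levels $v<v'$ with $f'(v)\ne f'(v')$ for which $\{u\le v\}$ and $\{u>v'\}$ both have positive measure. These sets are unions of lines in two different directions. By Fubini's theorem they intersect in a set of positive measure, which is impossible.
\end{proof}

We next describe $\rho$ near $J$. To a left state $\rho^-$ and a right state $\rho^+\neq\rho^-$ we associate
\begin{equation}\label{eq:jump}
\begin{gathered}
 s:=\frac{f(\rho^+)-f(\rho^-)}{\rho^+-\rho^-},\qquad \sigma:=\sgn(\rho^+-\rho^-),\qquad W(t,x):=\rho^\pm x-f(\rho^\pm)t\quad\text{for }\pm(x-st)\ge0,\\
 b(v):=\sigma\big[f(\rho^-)+s(v-\rho^-)-f(v)\big]\quad\text{for $v$ between $\rho^-$ and $\rho^+$},\qquad b(v):=0\quad\text{otherwise}.
\end{gathered}
\end{equation}
The wedge $W$ is the height function of the travelling jump, and by~\eqref{eq:mv} its entropy production is $b(v)\,dt\,dv$ on the line $x=st$. Note that $|s|\le L$ and $|b(v)|\le2L\dist(v,\{\rho^-,\rho^+\})$.

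\begin{theorem}[De Lellis, Otto and Westdickenberg~\cite{DOW03}]\label{th:DOW}
Let $f$ be smooth and satisfy \textup{(A2)}. Let $\rho$ be a bounded weak solution whose entropy production $m$ is a locally finite signed measure. Then $J$ is countably $\H^1$-rectifiable. For $\H^1$-a.e.\ $z\in J$, the functions $\rho(z+r\,\cdot)$ converge in $L^1_{\rm loc}$, as $r\to0$, to a function that is constant on each side of the approximate tangent line to $J$ at $z$.
\end{theorem}

\begin{lemma}\label{lem:graphs}
There are countably many disjoint compact sets $K_i=\{(t,\gamma_i(t)):t\in E_i\}\subset J$, with $\gamma_i$ of class $C^1$ and $\mu(J\setminus\bigcup_iK_i)=0$. There are also continuous functions $\rho_i^\pm:E_i\to[0,1]$ with $\rho_i^-(t)\ne\rho_i^+(t)$. With $s_{i,t}$, $b_{i,t}$, $W_{i,t}$ defined by~\eqref{eq:jump} from $\rho_i^\pm(t)$, they satisfy:
\begin{enumerate}[label=(\alph*)]
\item $\gamma_i'(t)=s_{i,t}$ for $t\in E_i$;
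\item $m=b_{i,t}(v)\,dt\,dv$ on $K_i\times(0,1)$;
\item $\sup_{|z'|\le r}|h(z+z')-h(z)-W_{i,t}(z')|=o(r)$ as $r\to0$, uniformly in $z=(t,\gamma_i(t))\in K_i$.
\end{enumerate}
\end{lemma}
\begin{proof}
Each measure in~\eqref{eq:kin} is the divergence of a bounded vector field, so it vanishes on $\H^1$-null sets~\cite{CF99}. Since $\eta''$ is arbitrary, so does $\mu$. Blow up~\eqref{eq:kin} at the points given by Theorem~\ref{th:DOW}. This identifies the restriction of the measure to $J$ as $([\eta(\rho)]\nu_t+[q(\rho)]\nu_x)\H^1$, where $\nu$ is the normal and $[\,\cdot\,]$ denotes the jump. Hence the part of $J$ where the two traces agree is $\mu$-null.

On the rest of $J$, the choice $\eta(v)=v$ shows that the tangent has direction $(1,s)$. Up to an $\H^1$-null set, this part is therefore covered by countably many $C^1$ graphs over the time axis on which (a) holds. On these graphs $|\nu_x|\,d\H^1=dt$, which gives (b). The blow-ups of $h$ are uniformly Lipschitz and their gradients converge in $L^1_{\rm loc}$, so (c) holds at each point. The theorems of Lusin and Egorov now provide the compact sets $K_i$.
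\end{proof}

\subsection{The recovery sequence}

We look for recovery sequences among the solutions of
\begin{equation}\label{eq:forced}
 \partial_t\rho_\vep+\partial_xj_\vep=0,\qquad j_\vep=f(\rho_\vep)+G(t,x,\rho_\vep)-\vep D(\rho_\vep)\partial_x\rho_\vep,\qquad\rho_\vep(0)=\rho(0).
\end{equation}
We call $G(t,x,p)$ a \emph{forcing} if it vanishes for $p$ near $0$ and $1$, and if it is smooth on each interval $[t_k,t_{k+1}]$ of a finite partition of $[0,T]$. It may jump at the times $t_k$.

For such $G$, standard parabolic theory~\cite{LSU68} gives a solution of~\eqref{eq:forced} with $\partial_x\rho_\vep\in L^2(\Omega)$ that is smooth on each $(t_k,t_{k+1}]\times\TT$. It takes values in $[0,1]$, because the constants $0$ and $1$ solve the equation. Define its height function $w$ by $\partial_xw=\rho_\vep$, $\partial_tw=-j_\vep$ and $w(0,\cdot)=h(0,\cdot)$. Then $w$ is continuous, $w-h$ is periodic in $x$, and on each $(t_k,t_{k+1}]$
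\begin{equation}\label{eq:HJ}
 \mathcal N[w]:=\partial_tw+f(\partial_xw)+G(t,x,\partial_xw)-\vep D(\partial_xw)\,\partial_x^2w=0 .
\end{equation}
Whatever the solution is, its cost satisfies
\begin{equation}\label{eq:costG}
 \I_\vep(\rho_\vep,j_\vep)\le\mathcal C_\vep(G):=\frac1{4\vep}\iint_\Omega\sup_{0<p<1}\frac{G(t,x,p)^2}{\chi(p)}\,dx\,dt .
\end{equation}
The next proposition is the core of the paper. It involves only the part of the cost that is carried by the jump set,
\[
 \I_J(\rho):=\int_{J\times(0,1)}\frac D\chi\,dm^+\le\I_0(\rho).
\]

\begin{prop}\label{prop:recovery}
Let $\I_0(\rho)<\infty$ and $\theta\in(0,1)$. For all sufficiently small $\vep$ there is a forcing $G$ such that
\[
 \mathcal C_\vep(G)\le(1+\theta)\big(\I_J(\rho)+\theta\big)\qquad\text{and}\qquad\|w-h\|_\infty\le C\theta,
\]
where $C$ depends only on $f$ and $T$.
\end{prop}

\begin{proof}
We choose, in this order, finitely many of the sets $K_i$, a time step $\tau$, a mollification scale $\ell$, and finally $\vep$.

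\emph{Step 1: Finitely many straight shocks.} Take $M$ and $c$ from Lemma~\ref{lem:comm}, and put $\delta:=c\theta/(4M)$. Choose $n$ such that $K:=K_1\cup\dots\cup K_n$ satisfies $\mu(J\setminus K)\le\delta$. By Egorov's theorem there is a compact set $K'\subset\Omega\setminus J$ with $\mu(\Omega\setminus(J\cup K'))\le\delta$, such that $\mu(B_r(z))/r\to0$ uniformly for $z\in K'$. Let $\mu'$ be the restriction of $\mu$ to $\Omega\setminus(K\cup K')$. Then
\begin{equation}\label{eq:mup}
 \mu'(\Omega)\le2\delta .
\end{equation}

Divide $[0,T]$ into intervals $I_k=[t_k,t_{k+1}]$ of equal length $\tau$. Call $(i,k)$ \emph{active} if $i\le n$ and $E_i\cap I_k\ne\emptyset$. For each active pair pick $t_{ik}\in E_i\cap I_k$, put $z_{ik}:=(t_{ik},\gamma_i(t_{ik}))$, and define
\[
 h_{ik}(z):=h(z_{ik})+W_{i,t_{ik}}(z-z_{ik}),\qquad y_{ik}(t,x):=x-\gamma_i(t_{ik})-s_{i,t_{ik}}(t-t_{ik}).
\]
Thus $h_{ik}$ is the tangent wedge at $z_{ik}$, and $y_{ik}$ is the signed horizontal distance to its edge. Consider the strips $S_{ik}(a):=\{(t,x):t\in I_k,\ |y_{ik}|\le a\tau\}$. All objects attached to a strip are repeated with period one in $x$; for height functions this includes adding the total mass $\int_\TT\rho\,dx$ at each repetition. Finally, put
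\[
 e_i(t):=\int_0^1\frac{D(v)}{\chi(v)}\big(b_{i,t}(v)-\theta\big)^+dv,\qquad t\in E_i .
\]
The integrand vanishes outside $P_\theta:=[\frac\theta{2L},1-\frac\theta{2L}]$, so $e_i$ is continuous on $E_i$.

We fix $\tau$ so small that the following hold.
\begin{enumerate}[label=(T\arabic*)]
\item For each $k$, the strips $S_{ik}(4)$ and their periodic copies are disjoint.
\item $K\cap(I_k\times\TT)\subset\bigcup_iS_{ik}(\frac12)$ for each $k$.
\item $|h-h_{ik}|\le\theta\tau/4$ on $S_{ik}(4)$.
\item $\sum_{(i,k)\text{ active}}\tau\,e_i(t_{ik})\le\I_J(\rho)+\theta$.
\end{enumerate}
Here (T1) is possible because the $K_i$ are disjoint and compact. Properties (T2) and (T3) follow from Lemma~\ref{lem:graphs}(a) and (c). For (T4), note that $e_i$ is uniformly continuous and that the measure of the $\tau$-neighbourhood of $E_i$ tends to $|E_i|$. The sum therefore tends to $\sum_{i\le n}\int_{E_i}e_i\,dt$, which is at most $\I_J(\rho)$ by Lemma~\ref{lem:graphs}(b).

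\emph{Step 2: The error away from these shocks.} Extend $h$ constantly in time outside $[0,T]$ and mollify it. For $t\in I_k$ let
\[
 R(t):=\sup\Big\{\big|\partial_th_\ell+f(\partial_xh_\ell)\big|(t,x):\ (t,x)\notin\textstyle\bigcup_iS_{ik}(1)\Big\}.
\]
This function is continuous on each $I_k$ and bounded by $2\|f\|_\infty$. We claim that for small $\ell$,
\begin{equation}\label{eq:R}
 \|h_\ell-h\|_\infty\le\theta\tau/4\qquad\text{and}\qquad\int_0^TR(t)\,dt\le\big(T+4\|f\|_\infty\big)\theta .
\end{equation}
The first bound is clear. For the second, discard the times within distance $M\ell$ of some $t_k$; for small $\ell$ they have measure at most $\theta$. Let $t$ be any other time with $R(t)>\theta$. By Lemma~\ref{lem:comm} there is a point $z=(t,x)$ outside the strips $S_{ik}(1)$ with
\[
 \mu(B_{M\ell}(z))>c\ell .
\]
If $(1+L)M\ell<\tau/2$, this ball misses $K$ by (T2). For small $\ell$ it also misses $K'$, since otherwise $\mu(B_{2M\ell}(z'))>c\ell$ for some $z'\in K'$. Hence
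\[
 \mu'\big((t-M\ell,t+M\ell)\times\TT\big)>c\ell .
\]
By~\eqref{eq:mup}, the integral of the left-hand side over $t$ is at most $4M\ell\delta$. The set of such times thus has measure at most $4M\delta/c=\theta$. This proves~\eqref{eq:R}, and we fix $\ell$.

\emph{Step 3: The forcing and its cost.} Choose $\kappa\in(0,\frac\theta{2L})$ such that $\chi(v)\le(1+\theta)\chi(p)$ whenever $v\in P_\theta$ and $|p-v|\le\kappa$. Let $\zeta\in C_c^\infty((-\kappa,\kappa);[0,1])$ satisfy $\zeta(0)=1$. Let $\Theta$ be smooth with $(u-2\theta)^+\le\Theta(u)\le(u-\theta)^+$.

Fix an active pair, and drop its indices from $\rho^\pm,s,\sigma,b$ and $y$. For $v$ between $\rho^-$ and $\rho^+$ define
\[
 a(v):=\sqrt{b(v)^2+\theta^2(v-\rho^-)^2(v-\rho^+)^2},\qquad\beta(v):=\Theta(b(v)).
\]
Then $|b|\le a\le|b|+\theta$ and $b^+-2\theta\le\beta\le b^+$, so that
\begin{equation}\label{eq:abb}
 0\le a+b-2\beta\le5\theta .
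\end{equation}
The function $a$ is Lipschitz, vanishes at $\rho^\pm$, and is smooth and positive in between. Hence the equation
\[
 D(P)P'=\sigma\,a(P),\qquad P(0)=\tfrac12(\rho^-+\rho^+)
\]
has a smooth monotone solution on $\RR$ with $P(\pm\infty)=\rho^\pm$ and $P'(\pm\infty)=0$. Where $b<0$ this is close to the usual viscous profile, and where $b>0$ it is close to its time reversal, as in~\cite{BD06,BBMN10}. On $S_{ik}(4)$ we set
\[
 G(t,x,p):=2\sigma\,\beta\big(P(y/\vep)\big)\,\zeta\big(p-P(y/\vep)\big),
\]
and we set $G:=0$ outside the strips. Since $\beta$ vanishes near $\rho^\pm$, the function $G$ is supported where $|y|=O(\vep)$. For small $\vep$ it is therefore a forcing supported in $\bigcup S_{ik}(\frac12)$.

Wherever $G\neq0$ we have $P\in P_\theta$ and $|p-P|\le\kappa$. Substituting $v=P(y/\vep)$, the contribution of $S_{ik}(4)$ to $\mathcal C_\vep(G)$ is at most
\[
 (1+\theta)\,\tau\int_\RR\frac{\beta(P(\xi))^2}{\chi(P(\xi))}\,d\xi=(1+\theta)\,\tau\int\frac{\beta(v)^2D(v)}{a(v)\chi(v)}\,dv\le(1+\theta)\,\tau\,e_i(t_{ik}).
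\]
In the last step we used $\beta\le a$ and $\beta\le(b-\theta)^+$. With (T4), this gives the bound on $\mathcal C_\vep(G)$.

\emph{Step 4: Barriers.} On $S_{ik}(4)$ we round off the wedge $h_{ik}$ by setting
\[
 \psi_{ik}(t,x):=h(z_{ik})+\big(s\rho^--f(\rho^-)\big)(t-t_{ik})+\vep\int_0^{y/\vep}P(\xi)\,d\xi .
\]
As $\vep\to0$, $\psi_{ik}\to h_{ik}$ uniformly on the strip. By (T3) and~\eqref{eq:R}, for small $\vep$,
\begin{equation}\label{eq:close}
 |\psi_{ik}-h|\le\theta\tau/2\qquad\text{and}\qquad|\psi_{ik}-h_\ell|<\theta\tau\qquad\text{on }S_{ik}(4).
\end{equation}
Evaluating $P$ at $y/\vep$, we have
\begin{equation}\label{eq:psi}
 \partial_x\psi_{ik}=P,\qquad\partial_t\psi_{ik}+f(P)=-\sigma b(P),\qquad\vep D(P)\,\partial_x^2\psi_{ik}=\sigma a(P).
\end{equation}

Let $\omega:\RR\to[-\theta\tau,\theta\tau]$ be smooth, with $|\omega'|\le2\theta$, $\omega=-\theta\tau$ on $[-\tau,\tau]$, and $\omega=\theta\tau$ outside $(-3\tau,3\tau)$. On $I_k\times\RR$ define
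\[
 \phi^+:=\min\{h_\ell,\ \psi_{ik}+\omega(y)\},\qquad\phi^-:=\max\{h_\ell,\ \psi_{ik}-\omega(y)\}\qquad\text{on }S_{ik}(4),
\]
and $\phi^\pm:=h_\ell$ outside the strips. By~\eqref{eq:close}, the second entry is strictly the selected one on $S_{ik}(1)$, and the first is strictly the selected one where $|y|\ge3\tau$. Hence $\phi^\pm$ is continuous, and $|\phi^\pm-h|\le2\theta\tau$.

We claim that for small $\vep$ the following holds. If $\varphi$ is one of the smooth functions $h_\ell$ and $\psi_{ik}\pm\omega(y)$, and if $\varphi=\phi^\pm$ and $\partial_x\varphi\in[0,1]$ at a point $(t,x)$, then
\begin{equation}\label{eq:res}
 \big|\mathcal N[\varphi](t,x)\big|<R(t)+6L\theta .
\end{equation}
There are three cases.
\begin{itemize}
\item If $\varphi=h_\ell$, the point lies outside the strips $S_{ik}(1)$. There $G=0$, so $|\mathcal N[\varphi]|\le R(t)+\vep\|D\|_\infty\|\partial_x^2h_\ell\|_\infty$.
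\item If $\varphi=\psi_{ik}\pm\omega(y)$ and $|y|\le\tau$, then $\omega'=\omega''=0$. By~\eqref{eq:psi} and $\zeta(0)=1$ we have $\mathcal N[\varphi]=\sigma(2\beta-b-a)(P)$. By~\eqref{eq:abb}, its modulus is at most $5\theta$.
\item If $\varphi=\psi_{ik}\pm\omega(y)$ and $|y|>\tau$, then $G=0$ and
\[
 \mathcal N[\varphi]=-\sigma b(P)\mp s\omega'+f(P\pm\omega')-f(P)-D(P\pm\omega')\big(P'\pm\vep\omega''\big).
\]
In this region $b(P)$ and $P'$ tend to zero uniformly as $\vep\to0$. Hence $|\mathcal N[\varphi]|\le4L\theta+o(1)$.
\end{itemize}
This proves~\eqref{eq:res}.

\emph{Step 5: Comparison.} Put $\Lambda(t):=\int_{t_k}^t(R+6L\theta)$ for $t\in I_k$. Suppose that the continuous periodic function $w-\phi^+-\Lambda$ attains its maximum over $I_k\times\RR$ at a point with $t>t_k$. Let $\varphi$ be a smooth entry that equals $\phi^+$ at this point. Since $\varphi\ge\phi^+$ nearby, $w-\varphi-\Lambda$ also has a local maximum there. At this point,
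\[
 \partial_x\varphi=\partial_xw\in[0,1],\qquad\partial_x^2w\le\partial_x^2\varphi,\qquad\partial_tw\ge\partial_t\varphi+\Lambda'.
\]
Then~\eqref{eq:HJ} and~\eqref{eq:res} give $0=\mathcal N[w]\ge\mathcal N[\varphi]+\Lambda'>0$, a contradiction. So the maximum is attained at $t=t_k$. In the same way, the minimum of $w-\phi^-+\Lambda$ is attained at $t=t_k$. Since $|\phi^\pm-h|\le2\theta\tau$, we obtain
\[
 \|(w-h)(t)\|_\infty\le\|(w-h)(t_k)\|_\infty+4\theta\tau+\Lambda(t),\qquad t\in I_k .
\]
Summing over $k$, and using $w(0)=h(0)$ and~\eqref{eq:R}, we conclude that
\[
 \|w-h\|_\infty\le\big((5+6L)T+4\|f\|_\infty\big)\theta.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}(iii)]
Apply Proposition~\ref{prop:recovery} with $\theta=\theta(\vep)$ tending to zero sufficiently slowly. Then $w\to h$ uniformly, and so $\rho_\vep\to\rho$ in $\X$. By~\eqref{eq:costG} the costs are bounded, so part (i) gives the strong convergence of $\rho_\vep$ and $j_\vep$. By part (ii),
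\begin{equation}\label{eq:sandwich}
 \I_0(\rho)\le\liminf_{\vep\to0}\I_\vep(\rho_\vep,j_\vep)\le\limsup_{\vep\to0}\mathcal C_\vep(G)\le\I_J(\rho)\le\I_0(\rho).
\end{equation}
The same chain holds with $\limsup$ in place of $\liminf$, so the costs converge to $\I_0(\rho)$.
\end{proof}

\subsection{Decomposing the limit cost}

The equality of all terms in~\eqref{eq:sandwich} says something about $\rho$ itself.

\begin{cor}\label{cor:conc}
If $\I_0(\rho)<\infty$, then $m$ is concentrated on $J\times(0,1)$, and
\[
 \I_0(\rho)=\sum_i\int_{E_i}\int_0^1\frac{D(v)}{\chi(v)}\,b_{i,t}^+(v)\,dv\,dt .
\]
Moreover $\rho\in C([0,T];L^2(\TT))$.
\end{cor}
\begin{proof}
The measure $m$ is finite and does not depend on $D$ or $\chi$. We may therefore apply the results above with $D=\chi=1$, both to $\rho$ and to the weak solution $\check\rho(t,x):=\rho(T-t,-x)$, whose entropy production is the reflection of $-m$. Then~\eqref{eq:sandwich} shows that $m^+$ and $m^-$ are concentrated on $J\times(0,1)$. The formula follows from Lemma~\ref{lem:graphs}(b).

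Next take a recovery sequence on $[t,t']$, again with $D=\chi=1$. Integrate~\eqref{eq:chain} with $\eta(v)=v^2/2$, use~\eqref{eq:young}, and let $\vep\to0$. This gives
\[
 \tfrac12\|\rho(t')\|_{L^2}^2\le\tfrac12\|\rho(t)\|_{L^2}^2+m^+\big((t,t')\times\TT\times(0,1)\big).
\]
Together with weak continuity, this shows that $\rho$ is right-continuous in $L^2$. The same argument for $\check\rho$ gives left-continuity.
\end{proof}

The continuity in time is also known from Vasseur's trace theorem~\cite{Vas01}.

\begin{example}
Only jumps with $\rho^->\rho^+$ have $b>0$, and for them $b(v)=(v-\rho^+)(\rho^--v)$. Each such jump costs
\[
 \rho^--\rho^+-\rho^-\rho^+\log\frac{\rho^-}{\rho^+}-(1-\rho^-)(1-\rho^+)\log\frac{1-\rho^+}{1-\rho^-}
\]
per unit time, which is the Jensen--Varadhan rate. For a flux that is neither convex nor concave, $b$ can change sign within a single jump, and only the levels with $b>0$ are charged.
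\end{example}

We now return to~\eqref{eq:PRS}. Let $\eta_*''=D/\chi$ with $\eta_*(\frac12)=\eta_*'(\frac12)=0$, and define the free energy $\V(\rho):=\int_\TT\eta_*(\rho)\,dx$. For $(\rho,j)$ as in Definition~\ref{def:Ieps}, the rescaled antisymmetric cost and Fisher information are
\[
 \mathcal A_\vep(\rho,j):=\frac1{4\vep}\iint\frac{(j-f(\rho))^2}{\chi(\rho)},\qquad\mathcal R_\vep(\rho):=\frac\vep4\iint\frac{D(\rho)^2(\partial_x\rho)^2}{\chi(\rho)} .
\]
Put $\D_\vep:=\mathcal A_\vep+\mathcal R_\vep$ for such pairs, and $\D_\vep:=\infty$ for all others. Put $\D_0(\rho):=\frac12\int\frac D\chi\,d|m|$ if $\rho$ is a weak solution and $m$ is a measure, and $\D_0(\rho):=\infty$ otherwise.

\begin{theorem}\label{th:EDP}
Assume in addition that $\eta_*$ is bounded.
\begin{enumerate}[label=(\roman*)]
\item For $\vep>0$ and for $\vep=0$ we have $\I_\vep=\D_\vep+\frac12\V(\rho(T))-\frac12\V(\rho(0))$.
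\item Theorem~\ref{th:main} holds with $\D_\vep,\D_0$ in place of $\I_\vep,\I_0$. Along every recovery sequence, $\mathcal A_\vep$ and $\mathcal R_\vep$ both converge to $\frac12\D_0(\rho)$.
\item A path $\rho\in\X$ is an entropy solution if and only if $\D_0(\rho)+\frac12\V(\rho(T))\le\frac12\V(\rho(0))$.
\end{enumerate}
\end{theorem}
\begin{proof}
\emph{(i)} Let $\eta_n''=D/(\chi+\frac1n)$ with $\eta_n(\frac12)=\eta_n'(\frac12)=0$, so that $\eta_n\uparrow\eta_*$. For $\vep>0$, replace $\chi$ by $\chi+\frac1n$ in~\eqref{eq:Ieps} and expand the square. By~\eqref{eq:chain}, the cross term is $\frac12\int[\eta_n(\rho(T))-\eta_n(\rho(0))]\,dx$. Monotone convergence gives the identity.

For $\vep=0$, note that $\I_0\le2\D_0$, so we may assume $\I_0(\rho)<\infty$. By~\eqref{eq:kin} and the continuity in Corollary~\ref{cor:conc},
\[
 \int\eta_n''\,dm^+-\int\eta_n''\,dm^-=\int_\TT\big[\eta_n(\rho(T))-\eta_n(\rho(0))\big]dx .
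\]
Let $n\to\infty$ and use $2m^+=|m|+m$.

\emph{(ii)} Compactness follows from $\I_\vep\le2\D_\vep$. Apply~\eqref{eq:test} and the Cauchy--Schwarz inequality to test functions with $|\varphi|\le D/\chi$. Along any convergent sequence with bounded $\D_\vep$ this gives
\begin{equation}\label{eq:equi}
 \D_0(\rho)\le\liminf2\sqrt{\mathcal A_\vep\mathcal R_\vep}\le\liminf\D_\vep .
\end{equation}
The sequence from Theorem~\ref{th:main}(iii) satisfies $\rho_\vep(0)=\rho(0)$, and $\V$ is weakly lower semicontinuous. By (i), it follows that $\limsup\D_\vep\le\D_0(\rho)$. Finally, \eqref{eq:equi} forces $(\sqrt{\mathcal A_\vep}-\sqrt{\mathcal R_\vep})^2\to0$ along any recovery sequence.

\emph{(iii)} By (i), the inequality says that $\I_0(\rho)=0$, which means that $\rho$ is a weak solution with $m\le0$.
\end{proof}

\section{Connection with large deviations}\label{sec:LDP}

Consider the exclusion process on $\ZZ/N\ZZ$ with jump rates $\vep N^2e^{\pm1/(2\vep N)}$ to the right and to the left, and take $f=\chi$, $\chi(v)=v(1-v)$, $D=1$. Fix a smooth profile $\rho^0:\TT\to(0,1)$, and deterministic initial configurations whose empirical densities converge weakly to $\rho^0$. Let $\mathbb P_{N,\vep}$ be the law of the empirical density on the Polish space $D([0,T];\Z)$.

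For fixed $\vep$, the laws $\mathbb P_{N,\vep}$ satisfy a large-deviation principle with speed $N$~\cite{KOV89,BFG13}. The good rate function $\hat\I_\vep(\,\cdot\,|\rho^0)$ equals $\hat\I_\vep$ on paths in $\X$ that start at $\rho^0$, and is infinite elsewhere. We define $\I_0(\,\cdot\,|\rho^0)$ in the same way. The next result shows that the limit cost is itself a rate function, for every integer field that diverges slowly enough.

\begin{cor}\label{cor:LDP}
There are integers $N_1<N_2<\dots$ with the following property. For every integer sequence $k_N\to\infty$ with $N_{k_N}\le N$ for large $N$, the laws $\mathbb P_{N,1/k_N}$ satisfy a large-deviation principle with speed $N$ and good rate function $\I_0(\,\cdot\,|\rho^0)$.
\end{cor}
\begin{proof}
Write $I_k:=\hat\I_{1/k}(\,\cdot\,|\rho^0)$ and $I:=\I_0(\,\cdot\,|\rho^0)$. By Theorem~\ref{th:main}, the $I_k$ are equicoercive and $\Gamma$-converge to $I$, so $I$ has compact sublevel sets. Let $(O_a)_{a\ge1}$ be a countable base of open sets. Enumerate the pairs of positive rationals as $(r_a,\delta_a)$, and put $C_a:=\{\dist(\cdot,\{I\le r_a\})\ge\delta_a\}$. Theorem~\ref{th:main} gives
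\[
 \limsup_k\inf_{O_a}I_k\le\inf_{O_a}I\qquad\text{and}\qquad\liminf_k\inf_{C_a}I_k\ge r_a .
\]
Choose increasing $N_k$ such that, for $N\ge N_k$ and $a\le k$,
\[
 \tfrac1N\log\mathbb P_{N,1/k}(O_a)\ge-\inf_{O_a}I_k-\tfrac1k,\qquad\tfrac1N\log\mathbb P_{N,1/k}(C_a)\le-\min\big\{r_a,\inf_{C_a}I_k\big\}+\tfrac1k .
\]
Along $k=k_N$, the lower bound then holds for each $O_a$, and hence for all open sets. For the upper bound, let $C$ be closed and let $0<r<\inf_CI$ be rational. Then $C$ has positive distance from the compact set $\{I\le r\}$. So $C\subset C_a$ for some $a$ with $r_a=r$, and the probability of $C$ is at most $e^{-N(r-o(1))}$.
\end{proof}

\section{Lattice gases in higher dimensions}\label{sec:d}

The lattice gases of~\cite[Sec.~5.3]{PRS24} live on $\TT^d$. For a constant field along the first coordinate vector $\mathbf e_1$, the rescaled cost is
\[
 \I^d_\vep(\rho,j):=\frac1{4\vep}\int_0^T\!\!\int_{\TT^d}\frac{|j-f(\rho)\mathbf e_1+\vep D(\rho)\nabla\rho|^2}{\chi(\rho)}\,dx\,dt,\qquad\partial_t\rho+\operatorname{div}j=0,
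\]
with the conventions of Definition~\ref{def:Ieps}. An additional smooth potential $U$, as in~\cite{PRS24}, adds $\vep\chi(\rho)\nabla U$ inside the square. This changes $(\I^d_\vep)^{1/2}$ by $O(\sqrt\vep)$ and does not affect the limit. We write $x=(x_1,y)$ with $y\in\TT^{d-1}$, and $\rho^y(t,x_1):=\rho(t,x_1,y)$. A weak solution is identified with its representative in $\X$.

\begin{theorem}\label{th:d}
Assume \textup{(A1)} and \textup{(A2)}. The contracted cost $\hat\I^d_\vep$ $\Gamma$-converges in $L^1((0,T)\times\TT^d;[0,1])$ to
\[
 \I^d_0(\rho):=\int_{\TT^{d-1}}\I_0(\rho^y)\,dy .
\]
\end{theorem}
\begin{proof}
\emph{Lower bound.} Let $\rho_\vep\to\rho$ in $L^1$ with bounded cost. The relations~\eqref{eq:chain}--\eqref{eq:test} hold with gradients and divergences in place of $\partial_x$. Hence $\partial_t\rho+\partial_{x_1}f(\rho)=0$, so $\rho^y$ is a weak solution for a.e.\ $y$.

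Let $\varphi_1=0,\varphi_2,\varphi_3,\dots$ be $C^1$-dense among the admissible functions of Definition~\ref{def:I0}. For smooth $\alpha_a\ge0$ with $\sum_{a\le n}\alpha_a\le1$, testing with $\sum_{a\le n}\alpha_a(y)\varphi_a$ gives
\[
 \int\sum_{a\le n}\alpha_a(y)\langle m^{\rho^y},\varphi_a\rangle\,dy\le\liminf\hat\I_\vep^d(\rho_\vep).
\]
The supremum of the left-hand side over the $\alpha_a$ is $\int\max_{a\le n}\langle m^{\rho^y},\varphi_a\rangle\,dy$. This increases to $\I_0^d(\rho)$ as $n\to\infty$.

\emph{Upper bound.} Let $\I_0^d(\rho)<\infty$ and $\delta>0$. Partition $\TT^{d-1}$ into small cubes $Q_a$, and choose points $y_a\in Q_a$ independently and uniformly at random. Put
\[
 X:=\sum_a|Q_a|\,\I_0(\rho^{y_a}),\qquad Y:=\sum_a\int_{Q_a}\|\rho^y-\rho^{y_a}\|_{L^1(\Omega)}\,dy .
\]
Then $\mathbb EX=\I_0^d(\rho)$, and $\mathbb EY\le\delta^2$ if the cubes are small. We can thus fix the points so that $X+Y/\delta\le\I_0^d(\rho)+\delta$.

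Let $G_a$ and $\rho_{a,\vep}$ be the forcing and the recovery sequence for $\rho^{y_a}$ from~\eqref{eq:sandwich}. Take $\alpha_a\in C_c^\infty(Q_a;[0,1])$ equal to one on an open cube $Q_a'$, where $\sum_a|Q_a\setminus Q_a'|\le\delta$. Let $\rho_\vep$ solve the continuity equation with
\[
 j_\vep=\Big(f(\rho_\vep)+\sum_a\alpha_a(y)\,G_a(t,x_1,\rho_\vep)\Big)\mathbf e_1-\vep D(\rho_\vep)\nabla\rho_\vep
\]
and with initial datum $\rho^{y_a}(0)$ on $\TT\times Q_a$. As in~\eqref{eq:costG},
\[
 \limsup_{\vep\to0}\I^d_\vep(\rho_\vep,j_\vep)\le\limsup_{\vep\to0}\sum_a|Q_a|\,\mathcal C_\vep(G_a)\le X .
\]
On $\TT\times Q_a'$, the functions $\rho_\vep$ and $\rho_{a,\vep}$ solve the same equation with the same initial datum. Kato's inequality, tested with a function $0\le\lambda\in C_c^\infty(Q_a')$ of $y$ alone, gives
\[
 \int|\rho_\vep(t)-\rho_{a,\vep}(t)|\,\lambda(y)\,dx\le\vep\,t\,\|D\|_\infty\|\Delta\lambda\|_{L^1}.
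\]
Therefore $\limsup_{\vep\to0}\|\rho_\vep-\rho\|_{L^1}\le Y+\delta T$. Since $X\le\I_0^d(\rho)+\delta$ and $Y\le\delta(\I_0^d(\rho)+\delta)$, a diagonal argument as $\delta\to0$ completes the proof.
\end{proof}

For $d\ge2$, bounded cost does not give compactness in $L^1$, because the limit equation does not damp oscillations transversal to the field.

\section{Conclusion and discussion}\label{sec:disc}

We have identified the limit of the MFT rate functional when the antisymmetric force dominates. Like the cost of a gradient flow, it is the sum of a dissipation and a free-energy difference, and its minimisers are exactly the physical solutions. The dissipation vanishes on classical solutions of the antisymmetric dynamics and is carried entirely by shocks. We close with three open questions.

\emph{Genuinely multi-dimensional fluxes.} The lower bound and Theorem~\ref{th:DOW} have counterparts in every dimension. Step~5 in the proof of Proposition~\ref{prop:recovery}, however, uses the height function, which exists only in one space dimension. Theorem~\ref{th:d} avoids this because its flux has a fixed direction.

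\emph{Faster diverging fields.} Corollary~\ref{cor:LDP} gives no explicit rate of growth for the field. Our construction uses only a comparison principle for heights and a forcing near finitely many segments. Both have analogues for attractive particle systems, so the construction may help with asymmetries of order one.

\emph{Density of entropy-splittable solutions.} It was proposed in~\cite{BBMN10} to prove the $\Gamma$-limsup inequality by showing that such solutions are dense in energy. Our proof bypasses that statement and does not establish it. To close the gap for the stochastic conservation laws of~\cite{Mar10}, one would need either this density or a version of Proposition~\ref{prop:recovery} with noise.

\end{document}
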